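\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\YY}{\mathcal Y}
\newcommand{\DD}{\mathcal D}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Sums of distinct powers]{Sums of distinct powers of 3 and 4 via potentials: Logarithmic density, primes, and other bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We control obstacles on many scales through the sum of the $c$th powers of their thicknesses. We use this accounting in frequency space to answer the following questions affirmatively:
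\begin{itemize}
\item Do the sums of distinct powers of $3$ and distinct powers of $4$ have positive upper density?
\item Does the same hold for sums of integers with restricted digits in any number of coprime bases, as soon as the dimensions add up to more than one?
\item Do these sumsets contain infinitely many primes?
\end{itemize}
In fact the logarithmic density of such a sumset exists, is positive, and equals its relative logarithmic density in the primes. This proves a conjecture of Erd\H os with logarithmic density in place of asymptotic density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about three questions on integers with restricted digits.

\begin{question}\label{q1}
Let $S_{3,4}$ be the set of integers $a+b$, where $a$ is a sum of distinct powers of $3$ and $b$ is a sum of distinct powers of $4$. Erd\H os conjectured that such sums have positive asymptotic density (see \cite{BEGL,HM}). In 2026 the lower density was shown to be zero (see \cite[Problem 125]{EP}). Is the upper density positive? Is there a notion of density for which the conjecture is true?
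\end{question}

\begin{question}\label{q2}
Burr, Erd\H os, Graham and Li \cite{BEGL} asked about bases $g_1,\ldots,g_r$ with $\sum_i\log2/\log g_i>1$, and Melfi \cite{Melfi} observed that some independence, such as pairwise coprimality, must be assumed. What happens in this generality, and for other sets of digits?
\end{question}

\begin{question}\label{q3}
Does $S_{3,4}$ contain infinitely many primes? If so, how many?
\end{question}

The difficulty is the same in all three. Whenever $3^j$ is close to $4^k$, some frequency has few nonzero digits in both bases over a long range, and the sums $a+b$ cluster. Such coincidences occur on infinitely many scales and can reinforce one another. To prove a dimension statement it suffices to show that they are rare. For a density statement their total effect has to be bounded.

Broderick, Fishman and Simmons \cite{BFS} faced a similar problem when they made the potential game of \cite{FSU} quantitative. They charge each obstacle the $c$th power of its thickness, and they show that a bound on the total charge survives the passage from one scale to the next. Our accounting has a similar form. Our obstacles are differences of frequencies, and the thickness of an obstacle is exponentially small in its number of nonzero digits. The resulting potential has the following properties:
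\begin{itemize}
\item[(a)] If it is small, then there are few frequencies with few nonzero digits.
\item[(b)] For every $c>0$, it is small once a very sparse set of scales is removed.
\item[(c)] On most ranges of scales, the removed ones contribute little.
\end{itemize}
These are proved in Sections \ref{secpotential}, \ref{seccost} and \ref{seccount} respectively. Section \ref{secapp} applies them to the three questions.

\section{Main results}

Fix pairwise coprime integers $g_1,\ldots,g_r\ge2$ and sets $\DD_i\subset\{0,\ldots,g_i-1\}$ with $0\in\DD_i$ and $\gcd\DD_i=1$. Let $A_i$ be the set of nonnegative integers whose base $g_i$ digits lie in $\DD_i$, and put
\[
S=A_1+\cdots+A_r,\qquad \delta_i=\frac{\log\#\DD_i}{\log g_i}.
\]
We first explain what answer to expect. The set $S$ has $O(N^{\delta_1+\cdots+\delta_r})$ elements below $N$, so it has density zero if $\sum\delta_i<1$. We assume from now on that
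\begin{equation}\label{super}
\delta_1+\cdots+\delta_r>1.
\end{equation}
In particular $r\ge2$.

Seen from far away, $S$ is a sum of Cantor sets whose relative sizes depend on the scale. Let
\[
\omega(T)=(-T\bmod\log g_i)_{i\le r}\in\prod_i\R/(\log g_i)\Z,
\]
and let $\Omega$ be the closure of $\omega(\R)$, with its Haar probability measure. Represent $\omega\in\Omega$ by coordinates $\omega_i\in[0,\log g_i)$, and let
\[
Y_\omega=\sum_{i=1}^re^{\omega_i}\sum_{j\ge1}d_{ij}g_i^{-j},
\]
where the $d_{ij}\in\DD_i$ are independent and uniform. Write $\mu_\omega$ for the law of $Y_\omega$ and $K(\omega)$ for its support. Then
\begin{equation}\label{inclusion}
S\cap[0,e^T)\subset e^TK(\omega(T)).
\end{equation}
If this is essentially the only constraint, the average density of $S$ should be
\[
\Theta=\int_\Omega\Leb\big(K(\omega)\cap[0,1]\big)\,d\omega.
\]
We prove that it is.

\begin{theorem}\label{main}
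Under \eqref{super}, we have $\Theta>0$ and
\[
\lim_{x\to\infty}\frac1{\log x}\sum_{\substack{n\in S\\1\le n\le x}}\frac1n=\Theta.
\]
\end{theorem}

This answers Question \ref{q2}. Since $\log2/\log3+1/2>1$, it also answers Question \ref{q1}.

\begin{corollary}
The set $S_{3,4}$ has positive logarithmic density, and hence positive upper density.
\end{corollary}

\begin{remark}
Some authors exclude the powers $3^0$ and $4^0$. Three translates of the resulting set cover $S_{3,4}$, so it too has positive upper density.
\end{remark}

The earlier lower bounds are all of the form $o(N)$. Hasler and Melfi \cite{HM}, improving on \cite{Melfi}, showed that $S_{3,4}$ has at least a constant times $N^{0.97777}$ elements below $N$. The transversality theorem of Glasscock, Moreira and Richter \cite{GMR} gives $N^{1-o(1)}$. On the real line, the corresponding dimension statements are due to Peres and Shmerkin \cite{PS}, Nazarov, Peres and Shmerkin \cite{NPS}, and Shmerkin \cite{Shmerkin}. It is also shown in \cite{NPS} that the convolution can be singular for a dense set of relative sizes. Recent criteria for absolute continuity \cite{ARW,JS} concern fixed measures, whereas here the relative sizes move with $N$.

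For Question \ref{q3}, we show that the primes are no less likely to lie in $S$ than other integers.

\begin{theorem}\label{primes}
Under \eqref{super},
\[
\lim_{x\to\infty}\frac1{\log x}\sum_{\substack{n\in S,\ n\le x\\ n\text{ prime}}}\frac{\log n}n=\Theta.
\]
\end{theorem}

The proofs use the Subspace Theorem and give no rate of convergence. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Constants may depend on the bases, on the digit sets, and on any indicated subscripts. We write $\|y\|$ for the distance from $y$ to $\Z$, and $e(y)=e^{2\pi iy}$. A set is \emph{$\rho$-separated} if its points are more than $\rho$ apart.

\section{The potential and its properties}\label{secpotential}

\begin{definition}
Let $\rho_0>\cdots>\rho_n>0$, and let $\FF\subset\R$ be $\rho_n$-separated and of diameter at most $\rho_0$. Two points $x,x'\in\FF$ \emph{split at $a$} if $\rho_a<|x-x'|\le\rho_{a-1}$. Suppose that each $x\in\FF$ has \emph{costs} $w_1(x),\ldots,w_{n+1}(x)\ge0$, with sum $w(x)$. For $1\le a\le b\le n$ let
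\[
w_{a,b}(x)=\sum_{i=a}^{b+1}w_i(x),\qquad
d(a,b)=\min\{w_{a,b}(x)+w_{a,b}(x'):x,x'\text{ split at }a\},
\]
with $\min\emptyset=\infty$. The \emph{$c$-potential} of $\FF$ is $\max_b\sum_{a\le b}e^{-c\,d(a,b)}$.
\end{definition}

Thus $e^{-d(a,b)}$ is the thickness at time $b$ of an obstacle created at time $a$. In \cite{BFS} a small potential produces many points. Here it limits their number, by an argument resembling the decoding of Schulman's tree codes \cite{Schulman}.

\begin{lemma}\label{potential}
Suppose that the $c$-potential of $\FF$ is at most $\alpha>0$. Then one can assign to each $x\in\FF$ a set of \emph{marks} $m(x)\subset\{1,\ldots,n\}$ with the following properties.
\begin{itemize}
\item[(i)] Summing over the sets $A$ that occur, we have
\[
\sum_A(2\alpha)^{-\#A}\max_{m(x)=A}e^{-4cw(x)}\le2.
\]
\item[(ii)] Let $f_a:\FF\to[0,1]$ have sum at most $K_a$ over every $\rho_a$-separated subset of diameter at most $\rho_{a-1}$. Then for every $A$,
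\[
\sum_{m(x)=A}\ \prod_{a\in A}f_a(x)\le\prod_{a\in A}2K_a.
\]
\item[(iii)] If moreover $4\alpha K_a\le1$ for all $a$, then $\sum_{x\in\FF}e^{-4cw(x)}\prod_{a\le n}f_a(x)\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $b_1=n$. Given $b_i$, let $a_i$ be the largest $a\le b_i$ such that some $x'$ splitting from $x$ at $a$ satisfies $w_{a,b_i}(x')\le w_{a,b_i}(x)$, and put $b_{i+1}=a_i-1$. Stop when there is no such $a$, and let $m(x)=\{a_1,a_2,\ldots\}$.

We have $d(a_i,b_i)\le2w_{a_i,b_i}(x)$, and each index lies in at most two of the intervals $[a_i,b_i+1]$. Hence $e^{-4cw(x)}\le\prod_ie^{-c\,d(a_i,b_i)}$. The sum of the right-hand side over all decreasing sequences of length $k$ is at most $\alpha^k$. This proves (i).

Suppose that $m(x)=m(x')=A$ and that $x,x'$ split at $a\notin A$. Let $b$ be the smallest of the $b_i$ with $b_i\ge a$. Since $a$ is not a mark of $x$, we have $w_{a,b}(x')>w_{a,b}(x)$. By symmetry the reverse inequality holds too, which is absurd. So points with mark set $A$ split only at elements of $A$.

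Such a point is therefore determined by its cells $\lfloor x/\rho_a\rfloor$ for $a\in A$. Once the cells for the marks below $a$ are fixed, the remaining points have diameter at most $\rho_{a-1}$. Treating even and odd cells separately, we see that the maxima of $f_a$ on their cells at level $a$ sum to at most $2K_a$. This gives (ii). Finally, (iii) follows from (i) and (ii).
\end{proof}

\section{The cost of a frequency}\label{seccost}

\begin{definition}
A \emph{site} is a power $\lambda=g_i^j$ with $j\ge0$, labelled by its base. Its \emph{depth} is $\log\lambda$. The \emph{depth} of a frequency $\theta\ne0$ is $-\log|\theta|$. For $I\subset\R$, the \emph{cost} of $\theta$ on $I$ is
\[
w(\theta;I)=\sum_{\log\lambda\in I}\|\lambda\theta\|.
\]
Let $\eta=1/(8\max_ig_i)$. A site $\lambda$ is \emph{active} for $\theta$ if $\|\lambda\theta\|\ge\eta$.
\end{definition}

The cost is even and subadditive in $\theta$. If $\|y\|\le2\eta$, then $\|g_iy\|=g_i\|y\|$. So a run of inactive sites in one base costs $O(1)$, and the number $k$ of active sites in an interval $I$ satisfies
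\begin{equation}\label{active}
\eta k\le w(\theta;I)\lesssim k+1.
\end{equation}
Write $p=g_1$ and $q=g_2$. If $\xi_j$ is the nearest integer to $p^j\theta$, then
\begin{equation}\label{digits}
\xi_{j+1}-p\xi_j\text{ is bounded, and it vanishes unless $p^j$ is active.}
\end{equation}
The same holds for $q$.

We use two Diophantine results. The first is Baker's bound in its refined form; see \cite{Baker} and \cite[Theorem 1.1]{Bugeaud}. If $a,b\in\Z$, if $\gamma>0$ is a rational of logarithmic height at most $s$ with $s\ge1$, and if $\mathcal L=a\log p+b\log q+\log\gamma\ne0$, then
\begin{equation}\label{baker}
-\log|\mathcal L|\lesssim s\log\big(2+(|a|+|b|)/s\big).
\end{equation}
The second is Evertse's theorem \cite[Theorem 2]{Evertse} over $\mathbb Q$. Let $[x]$ be the largest divisor of $x$ coprime to $pq$. If $x=x_1+\cdots+x_n$ is a sum of integers with no vanishing nonempty subsum, then
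\begin{equation}\label{evertse}
|x|\prod_i[x_i]\gtrsim_n\max_i|x_i|^{9/10}.
\end{equation}
If $\gcd(x_1,\ldots,x_n)=1$, then this holds with $[x]$ in place of $|x|$.

\subsection{Pairs of cheap frequencies}

\begin{definition}
Let $1\le s\le J$. A number $\tau\ge0$ is an \emph{$(s,J)$-gap} if some $\theta$ of depth $\tau$ satisfies $\|\lambda\theta\|\le2\eta$ at all sites with depth in $[\tau+s,\tau+J)$.
\end{definition}

The next lemma follows Stewart's method \cite{Stewart}.

\begin{lemma}\label{gaps}
\textup{(i)} If $\tau\ge\log2$ is an $(s,J)$-gap, then $J\lesssim s\log(2+\tau+s)$.

\textup{(ii)} There is a constant $C$ such that if two $(s,J)$-gaps are at distance $\Delta\ge Cs$, then $J\lesssim s\log(2+\Delta/s)$.
\end{lemma}

\begin{proof}
We may take $\theta>0$. Let $p^j$ and $q^k$ be the first powers with depth at least $\tau+s$, and let $\xi,\zeta\asymp e^s$ be the nearest integers to $p^j\theta$ and $q^k\theta$. The gap forces $\|p^j\theta\|,\|q^k\theta\|\lesssim e^{s-J}$, so
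\[
j\log p-k\log q+\log(\zeta/\xi)=O(e^{-J}).
\]
In (i) this form is nonzero, since otherwise $p^j$ would divide $\xi$, although $0<\xi<p^j$. In (ii) we subtract the two forms. The difference is nonzero, since $p^{j-j'}q^{k'-k}$ has height at least $\Delta-O(1)$ while the remaining rational has height $O(s)$. Now apply \eqref{baker}.
\end{proof}

\begin{lemma}\label{pairs}
Let $\theta,\theta'$ have depths $\tau\ge0$ and $\tau'=\tau+\Delta$. Let $H\le\Delta$ be larger than a suitable constant, and put
\[
W=w\big(\theta;\tau+[\Delta/H,\Delta/2)\big)+w\big(\theta';\tau'+[\Delta/H,\Delta/2)\big).
\]
Then $W\gtrsim\log H/\log\log H$. If $\Delta\ge\Delta_0(H)$, then $W\ge\sqrt H$.
\end{lemma}

\begin{proof}
There are at most $W/\eta$ offsets in $[\Delta/H,\Delta/2)$ at which either frequency has an active site. Unless $W\gtrsim\log H$ already, there are therefore $s<J$ in this range, with $\log(J/s)\gtrsim(\log H)/(W+1)$, such that both $\tau$ and $\tau'$ are $(s,J)$-gaps. We have $J/s\lesssim\log H$, by Lemma \ref{gaps}(ii) if $\Delta\ge Cs$ and trivially otherwise. The first assertion follows.

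Now suppose that $W<\sqrt H$, and take $\theta,\theta'>0$. By \eqref{digits} we have $\theta=P(1+O(e^{-\Delta/2}))$, where $P$ is a sum of $O(\sqrt H)$ terms $\gamma p^{-j}$ with $\gamma\in\Z\setminus\{0\}$ and $j\log p\in[\tau,\tau+\Delta/2)$. One coefficient is $O(e^{\Delta/H})$ and the others are bounded. Let $Q$ be the corresponding sum in base $q$, and define $P',Q'$ from $\theta'$.

Multiply $PQ'$ and $P'Q$ by the product of the last powers of $p$ and $q$ with depth below $\tau'+\Delta/2$. This gives integers $X,X'\asymp e^{2\Delta}$ with
\begin{equation}\label{close}
|X-X'|\lesssim e^{3\Delta/2}.
\end{equation}
Each is a sum of $O(H)$ terms $\gamma p^aq^b$ with $a,b\ge0$. Only $O(\sqrt H)$ terms involve an unbounded coefficient, so the product $\Gamma$ of all the $|\gamma|$ satisfies
\[
\log\Gamma\le C\Delta/\sqrt H+O_H(1).
\]
The terms of $X$ have $a\log p\ge\Delta-O(1)$, and those of $X'$ have $a\log p\le\Delta/2$. So the ratio of a term of $X$ to a term of $X'$ has height at least $\Delta/3$.

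Take a minimal vanishing subsum of $X-X'$, divide it by its greatest common divisor, and move one term to the other side. The second form of \eqref{evertse} shows that all ratios of its terms have height at most $2\log\Gamma+O_H(1)<\Delta/3$. So the subsum lies within $X$ or within $X'$, and deleting it changes neither number. After all such deletions, \eqref{evertse} gives $|X-X'|\,\Gamma\gtrsim_He^{9\Delta/5}$. This contradicts \eqref{close}.
\end{proof}

Our first application of the potential is to the depths themselves.

\begin{proposition}\label{depths}
Let $c>0$. Let $\mathcal T\subset[0,\infty)$ be $1$-separated and of diameter at most $D$, and for $\tau\in\mathcal T$ let $\theta_\tau$ have depth $\tau$. Then
\[
\sum_{\tau\in\mathcal T}\exp\big(-c\,w(\theta_\tau;[\tau,\tau+D))\big)\lesssim_c1.
\]
\end{proposition}

\begin{proof}
Let $H$ be large in terms of $c$, put $\rho_i=DH^{-i}$, and let $n\ge1$ be maximal with $\rho_{n+1}\ge\max(1,\Delta_0(H))$. If there is no such $n$, then $\#\mathcal T\lesssim_c1$. After splitting $\mathcal T$ into $O_c(1)$ parts, we may assume that it is $\rho_n$-separated.

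Give $\tau$ the costs $w_i(\tau)=w(\theta_\tau;\tau+[\rho_i,\rho_{i-1}))$. Lemma \ref{pairs}, applied with $H$ and with $H^{b-a+1}$, gives $d(a,b)\gtrsim\sqrt H+\sqrt{b-a+1}$. For large $H$ the $(c/4)$-potential is thus at most $1/(4H+4)$. Apply Lemma \ref{potential}(iii) with $f_a=1$ and $K_a=H+1$.
\end{proof}

\subsection{Clean sets}

Let $I_i=[u+(i-1)L,u+iL)$, for $1\le i\le n+1$, be consecutive \emph{blocks} in $[0,\infty)$, of total length $D$. We always assume that $L\ge C_1\log D$ and $L\ge C_1$, where $C_1$ is a large constant. For sets of frequencies we use the scales $\rho_i=e^{-u-iL}$ and the costs $w_i(\theta)=w(\theta;I_i)$. Two frequencies then split at $i$ exactly when their difference has depth in $I_i$.

\begin{definition}
Let $1\le h\le L$. A depth $\tau\in I_1\cup\cdots\cup I_n$ is \emph{light} if $w(\theta;[\tau,\tau+L))\le h$ for some $\theta$ of depth $\tau$. A $\rho_n$-separated set of diameter at most $\rho_0$ is \emph{clean} if none of its differences has light depth.
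\end{definition}

\begin{lemma}\label{clean}
\textup{(i)} The light depths meet at most $Y=\exp(Ch\log(2L/h))$ intervals $[j,j+1)$ with $j\in\Z$.

\textup{(ii)} Every $\rho_n$-separated set of diameter at most $\rho_0$ can be partitioned into at most $4^Y$ clean sets.

\textup{(iii)} For every $c>0$, the $c$-potential of a clean set is $O_c(e^{-ch/2}\log D)$.
\end{lemma}

\begin{proof}
(i) Let $\theta>0$ witness that $\tau$ is light. Let $p^j,q^k$ be the last powers with depth below $\tau+L$, and let $\xi,\zeta\asymp e^L$ be the nearest integers to $p^j\theta$ and $q^k\theta$. By \eqref{digits} there are $\exp(O(h\log(2L/h)))$ possibilities for $(\xi,\zeta)$. If two light depths give the same pair, then $(j-j')\log p-(k-k')\log q=O(e^{-L})$. For large $C_1$, \eqref{baker} forces $j=j'$, so the depths differ by $O(1)$.

(ii) For each interval $[j,j+1)$ in (i), colour $\theta$ by $\lfloor e^{j+1}\theta\rfloor\bmod4$. Points of the same colour are at distance less than $e^{-j-1}$ or more than $e^{-j}$.

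(iii) Fix $b$. For each $a$ with $d(a,b)<\infty$, let $\theta_a$ be the difference of a pair attaining $d(a,b)$, and let $\tau_a\in I_a$ be its depth. By subadditivity,
\[
d(a,b)\ge w\big(\theta_a;[\tau_a,\tau_a+(b-a+1)L)\big)>h.
\]
Group the indices $a$ by parity and by the dyadic range $[2^l,2^{l+1})$ containing $b-a+1$. Proposition \ref{depths}, with diameter $2^lL$, bounds the sum of $e^{-c\,d(a,b)/2}$ over each of the $O(\log D)$ groups by $O_c(1)$.
\end{proof}

\section{Counting frequencies}\label{seccount}

For a site $\lambda$ in base $g_i$, let $\phi_\lambda(y)$ be the average of $e(dy)$ over $d\in\DD_i$. Fix an integer $\nu\ge2$ with $(1-1/\nu)\sum\delta_i>1$, and put
\[
\Phi(\theta;I)=\prod_{\log\lambda\in I}|\phi_\lambda(\lambda\theta)|^2,\qquad\Psi=\Phi^{1-1/\nu}.
\]
Our assumptions on $\DD_i$ give $|\phi_\lambda|<1$ off $\Z$. So by \eqref{active} there is $c_0>0$ with
\begin{equation}\label{spare}
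\Phi(\theta;I)\lesssim\Psi(\theta;I)e^{-c_0w(\theta;I)}
\end{equation}
for all intervals $I$. For $I=[u,v)\subset[0,\infty)$ let
\[
Z_c(I)=\sup_\FF\sum_{\theta\in\FF}\Psi(\theta;I)e^{-cw(\theta;I)},\qquad
Z'_c(I)=\sup_\FF\sum_{\theta\in\FF}e^{-cw(\theta;I)},
\]
where $\FF$ ranges over the $e^{-v}$-separated sets of diameter at most $e^{-u}$.

\subsection{Bounds valid on all intervals}

\begin{lemma}\label{subexp}
We have $Z_0(I)\le e^{o(|I|)}$, uniformly in $I$, as $|I|\to\infty$.
\end{lemma}

\begin{proof}
We first claim that if $Y'_\omega$ is an independent copy of $Y_\omega$, then
\begin{equation}\label{correlation}
\sup_{\omega\in\Omega}\PP(|Y_\omega-Y'_\omega|\le e^{-L})\le e^{-L+o(L)}.
\end{equation}

We use the case $q=2$ of Shmerkin's theorem \cite[Theorem 1.11]{Shmerkin}, which says the following. Let $U$ be a uniquely ergodic map of a compact metric space, let $0<\beta<1$, and let $\mu_x$ be the law of $\sum_{n\ge0}\beta^nV_n$, where the $V_n$ are independent with laws $\kappa(U^nx)$. Assume that the $\kappa(x)$ have boundedly many atoms in a fixed interval, that each $\mu_x$ is non-atomic, and that $\kappa(x)$ and $\mu_x$ are continuous off a closed null set. Assume also that for almost every $x$ there is $R$ such that, for infinitely many $n$, distinct choices of $V_0,\ldots,V_{n-1}$ give partial sums at least $\beta^{Rn}$ apart. Then, uniformly in $x$, the sum of $\mu_x(Q)^2$ over dyadic intervals $Q$ of length $\rho$ is $\rho^{\min(s,1)+o(1)}$, where $s=\int\log\|\kappa(x)\|_2^2\,dx/\log\beta$.

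Write $\omega+t$ for $\omega$ with $t$ added to each coordinate. Choose $t>0$ for which $U\omega=\omega+t$ is uniquely ergodic on $\Omega$, and put $\beta=e^{-t}$. Let $\kappa(\omega)$ be the law of the part of $Y_\omega$ with $e^{\omega_i}g_i^{-j}\ge\beta$. Only the separation needs checking.

The projection of $\Omega$ to any two coordinates is onto, since $\log g_i/\log g_j$ is irrational. So $\Omega$ has a tangent vector $v$ with distinct coordinates. Along a segment $\omega+yv$, $0\le y\le1$, the difference of the partial sums for two distinct choices of digits is, on each of boundedly many pieces, one of $e^{O(n)}$ functions $\sum_iz_ie^{v_iy}$ with $\max|z_i|\ge e^{-O(n)}$. By the Vandermonde determinant, at each point one of the derivatives of order less than $r$ is $\gtrsim\max|z_i|$ in absolute value. Hence such a function has modulus less than $\eps\max|z_i|$ on a set of measure $O(\eps^{1/r})$. For large $R$, the Borel--Cantelli lemma and Fubini's theorem give the separation. They also show that $s=\sum\delta_i$, and \eqref{correlation} follows.

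For $0\le m<\nu$, let $\Phi_m$ be the product $\Phi$ without the sites $g_i^j$ with $j\equiv m\pmod\nu$. Then $\Psi=\prod_m\Phi_m^{1/\nu}\le\sum_m\Phi_m$. Setting the omitted digits to zero gives digit sets in the bases $g_i^\nu$ that still satisfy \eqref{super}. So \eqref{correlation}, whose proof did not use $\gcd\DD_i=1$, holds for them too.

Let $V$ be the random sum $\sum d_\lambda\lambda$ in these new bases, over the sites with depth in $[u,v-C)$. For a suitable constant $C$ we have $\Phi_m(\theta;I)\le|\mathbb E\,e(\theta V)|^2$. For $\FF$ as in the definition of $Z_0(I)$, the double large sieve \cite[Lemma 2.4]{BI} gives
\[
\sum_{\theta\in\FF}|\mathbb E\,e(\theta V)|^2\lesssim e^{v-u}\,\PP(|V-V'|\le e^u),
\]
where $V'$ is an independent copy. Finally $V=e^{v-C}Y_{\omega(v-C)}+O(e^u)$ for the new system, so \eqref{correlation} completes the proof.
\end{proof}

The potential improves this bound considerably.

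\begin{lemma}\label{power}
Let $\eps,c>0$. If $|I|$ is large enough, then $Z_c(I)\le\exp(|I|^\eps)$. The same holds for $Z'_c(I)$ if $c$ is large in terms of $\eps$.
\end{lemma}

\begin{proof}
Let $D=|I|$. Divide $I$ into $n+1$ blocks of length $L\in[C_1\log D,2C_1\log D]$. Put $h=\gamma L$, with $\gamma=\gamma(\eps)$ so small that $Y\le D^{\eps/2}$. By Lemma \ref{clean}, any admissible $\FF$ splits into at most $(e^L+1)4^Y$ clean sets, each with $(c/4)$-potential $O_c(e^{-c\gamma L/8}\log D)$.

For $Z_c$, apply Lemma \ref{potential}(iii) with $f_a=\Psi(\cdot\,;I_a)$ and $K_a=e^{o(L)}$. For $Z'_c$, apply it with $f_a=1$ and $K_a=e^L+1$, taking $c>8/\gamma$. In both cases each clean set contributes at most $2$.
\end{proof}

\subsection{Bounds below a regular scale}

It remains to remove the factor $4^Y$. We do this below scales $T$ that are not preceded by long gaps.

\begin{definition}
Let $3\le t\le T-\log2$. We call $T$ \emph{regular at $t$} if there is no $(s,J)$-gap $\tau$ with
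\[
\tau\ge T-t,\qquad\tau+J\le T,\qquad J\ge s(\log t)^2.
\]
We call $T$ \emph{$t_0$-regular} if it is regular at every $t\in[t_0,T-\log2]$.
\end{definition}

\begin{lemma}\label{regular}
The numbers $T$ that are not $t_0$-regular have upper density $O(1/t_0)$.
\end{lemma}

\begin{proof}
Let $t_0$ and $U$ be large and let $T\in[U,2U]$. By Lemma \ref{gaps}(i), $T$ is regular at every $t\ge\sqrt U$. Suppose that it is not regular at some $t\in(t'/2,t']$, where $t'\le2\sqrt U$ is a power of $2$. Then $[T-t',T]$ contains an $(s,s(\log t')^2/4)$-gap, where $s\le2t'$ is a power of $2$. By Lemma \ref{gaps}(ii), two such gaps with the same $s$ are at distance $O(t')$ or at least $t'^3$. So these $T$ have measure $O(t'(1+U/t'^3)\log t')$. The sum over $t'\ge t_0$ is $O(\sqrt U\log U+U/t_0)$.
\end{proof}

In the rest of this section $t\le T-\log 2$ is large, and we put
\[
\ell=\log t,\qquad h=\ell^{1/10},\qquad I=[T-t,T-\sqrt t/2),\qquad I'=[T-t,T-\sqrt t).
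\]
All blocks have length $L\in[C_1\ell,2C_1\ell]$, so that $Y\le\exp(\ell^{1/5})$. By Lemma \ref{power} there is a constant $C_2$ such that, for each fixed $c>0$ and large $t$, every block $I_a$ satisfies
\begin{equation}\label{block}
2Z_c(I_a)\le\exp(\ell^{1/20}),\qquad 2Z'_{C_2}(I_a)\le\exp(\ell^{1/20}).
\end{equation}

Partition $\R/\Z$ into the arc $(-\eta,\eta)$ and finitely many arcs of length at most $\eta$. The \emph{pattern} of $\theta$ on a set of sites $R$ records, for each $\lambda\in R$, the arc containing $\lambda\theta$. We write $w(\theta;R)=\sum_{\lambda\in R}\|\lambda\theta\|$.

We will show that the choices made at light depths can be read off from the pattern on a set that carries little cost. The next lemma says that there are few such patterns. Its proof adds many frequencies together, so that the factor $4^Y$ is paid once for all the summands.

\begin{lemma}\label{patterns}
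Let $c>0$, let $t$ be large in terms of $c$, and let $k\ge\ell^{1/2}$. Let $R$ be a set of sites with depths in $[T-t,T-3\sqrt t/4]$. Suppose that $\YY$ has diameter at most $e^{t-T}$, that its elements have distinct patterns on $R$, and that
\[
w(\theta;I)\le k,\qquad w(\theta;R)\le k\ell^{-1/2}\qquad(\theta\in\YY).
\]
Then $\#\YY\le e^{ck}$.
\end{lemma}

\begin{proof}
Fix $0<\eps<1/10$. We show that $\#\YY\le e^{O(\eps k)}$, with an implied constant independent of $\eps$. Divide $I$ into $n+1$ blocks. For a set $A$ of blocks, write $w(\theta;A)$ for the cost on their union.

\emph{Step 1: Passing to a spread subfamily.} Let $M_i=\lceil\exp(\ell^{1/5})\rceil\lceil\ell\rceil^{2i}$, and start with $\YY_0=\YY$ and $P_0=\emptyset$. Suppose that there is a set $A$ of at most $M_{i+1}k/2$ blocks, disjoint from $P_i$, such that $w(\theta;A)\ge\eps k$ for a proportion at least $e^{-\eps^2k}$ of $\YY_i$. Then let $\YY_{i+1}$ consist of these $\theta$, and put $P_{i+1}=P_i\cup A$.

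By induction $\#P_i\le M_ik$, and $w(\theta;P_i)\ge i\eps k$ on $\YY_i$. So the process stops at some $i\le1/\eps$. Put $\YY'=\YY_i$, $P=P_i$ and $M=M_{i+1}$. Then
\[
\#\YY'\ge e^{-\eps k}\#\YY,\qquad\#P\le Mk/\ell^2,\qquad Y\le M\le\exp(2\ell^{1/5}).
\]
Let $\theta_1,\ldots,\theta_M$ be independent uniform elements of $\YY'$.

\emph{Step 2: There are few typical sums.} Let $\Sigma$ be a maximal $\rho_n$-separated subset of the set of all sums of $M$ elements of $\YY'$. Its elements cost at most $Mk$ on $I$. It splits into at most $M4^Y=e^{o(Mk)}$ clean sets. Apply Lemma \ref{potential} to each of them with exponent $\eps^4$. By Lemma \ref{clean}(iii) we may take $2\alpha=e^{-\eps^4h/3}$. By part (i), at most $e^{5\eps^4Mk}$ pairs consisting of a clean set and a mark set occur, and each mark set has at most $13Mk/h$ elements.

Fix a mark set $A$ that occurs. Since Step 1 stopped, the probability that $w(\theta_j;A\setminus P)\ge\eps k$ for at least $\eps M$ indices $j$ is at most $2^Me^{-\eps^3Mk}$. So with probability at least $3/4$, we have $\sum_jw(\theta_j;A\setminus P)\le2\eps Mk$ for all such $A$ simultaneously. On this event $\sum_j\theta_j$ is within $\rho_n$ of an element of
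\[
\Sigma'=\{y\in\Sigma:w(y;m(y)\setminus P)\le3\eps Mk\},
\]
because a perturbation by $\rho_n$ changes the cost on the first $n$ blocks by $O(1)$.

Apply Lemma \ref{potential}(ii) with $f_a=1$ for $a\in P$ and $f_a=e^{-C_2w_a}$ otherwise. By \eqref{block},
\[
\#\Sigma'\le e^{5\eps^4Mk}\,e^{3C_2\eps Mk}\,(2e^L+2)^{\#P}\exp(13\ell^{1/20}Mk/h)=e^{O(\eps Mk)}.
\]

\emph{Step 3: Recovering the summands.} For $\lambda\in R$ let $\sigma_\lambda=\mathbb E\|\lambda\theta_1\|$. Call $\lambda$ \emph{popular} if $\sigma_\lambda\ge M^{-3}$. There are at most $M^3k$ popular sites. Call an unpopular site \emph{cancelled} if it is active for some $\theta_j$ but $\|\lambda\sum_j\theta_j\|<\eta/2$. In that case the other summands contribute at least $\eta/2$ at $\lambda$. By independence and Markov's inequality, this has probability $O(M^2\sigma_\lambda^2)=O(\sigma_\lambda/M)$. So with probability at least $3/4$ there are $O(k/M)$ cancelled sites. Since $\#R\lesssim t$, there are at most $e^k$ possible sets of this size.

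At least half of all tuples satisfy both this condition and that of Step 2. For such a tuple, specify the nearby $y\in\Sigma'$ and the cancelled sites. For $\lambda\in R$ we have $\lambda\rho_n=o(1)$. So a site of $R$ that is active for some $\theta_j$ is popular, is cancelled, or satisfies $\|\lambda y\|\ge\eta/3$. This leaves a known set of at most $2M^3k$ sites.

Each $\theta_j$ has at most $k\ell^{-1/2}/\eta$ active sites in $R$. The number of possibilities for its pattern is therefore at most
\[
\exp\big(O(k\ell^{-1/2}\log(M\ell))\big)\le e^{\eps k},
\]
and the pattern determines $\theta_j$. Altogether $(\#\YY')^M\le e^{O(\eps Mk)}$, as required.
\end{proof}

\begin{proposition}\label{mainbound}
Let $c>0$, let $t$ be large in terms of $c$, and let $T$ be regular at $t$. If $\FF$ is $e^{\sqrt t-T}$-separated and has diameter at most $e^{t-T}$, then
\[
\sum_{\theta\in\FF}\Psi(\theta;I')e^{-cw(\theta;I)}\le\exp(\ell^{1/2}).
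\]
\end{proposition}

\begin{proof}
Let $\FF_k=\{\theta\in\FF:w(\theta;I)\le k\}$. We show that for every fixed small $c$ and all $k\ge\ell^{1/2}$,
\begin{equation}\label{level}
\sum_{\theta\in\FF_k}\Psi(\theta;I')\le4e^{6ck}.
\end{equation}
Summing over $k$ then gives the proposition with $7c$ in place of $c$, which suffices.

Divide $I'$ into $n$ blocks and append one more, which lies in $I$. Let $B$ be the set of integers $j$ such that $[j,j+1)$ contains a light depth. We may assume that the sum in \eqref{level} is nonzero. Choose $\theta\in\FF_k$ with probability proportional to $\Psi(\theta;I')$. Let $\sigma$ be the measure on $\R$ that places mass $\mathbb E\|\lambda\theta\|$ at the depth of each site in $I$, and an additional mass $k/Y$ at each point of $B$. Its total mass is at most $2k$.

For $j\in B$, consider the intervals $[j-\rho,j+\rho]$ with $\rho=\ell^3,\ell^6,\ldots$ and $\ell^3\rho\le\sqrt t/4$. There are $\gtrsim\ell/\log\ell$ of them, and their masses lie between $k/Y$ and $2k$. Since $\log Y\le\ell^{1/5}$, one of them satisfies
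\[
\sigma\big((j+\rho,j+\ell^3\rho]\big)\le\ell^{-3/4}\sigma\big([j-\rho,j+\rho]\big).
\]
Choose one such interval for each $j$, and pass to a subfamily with the same union that covers no point more than twice. Let $R$ be the set of sites with depth in one of the corresponding intervals $(j+\rho,j+\ell^3\rho]$. Then $\mathbb E\,w(\theta;R)\le4k\ell^{-3/4}$. So $w(\theta;R)\le k\ell^{-1/2}$ with probability at least $1/2$. By Lemma \ref{patterns}, these $\theta$ have at most $e^{ck}$ patterns on $R$.

We claim that the elements with a given pattern form a clean set. Otherwise two of them have a difference $\theta$ of light depth $\tau$, and $\tau$ lies in one of the chosen intervals $[j-\rho,j+\rho]$. Since $\|\lambda\theta\|\le2\eta$ on $R$, the number $\tau$ is a $(3\rho,(\ell^3-1)\rho)$-gap. This contradicts regularity.

Apply Lemma \ref{potential}(iii) to each of these clean sets with $f_a=\Psi(\cdot\,;I_a)e^{-cw_a}$. Its hypothesis holds by \eqref{block} and Lemma \ref{clean}(iii). Hence each pattern contributes at most $2e^{5ck}$ to the sum in \eqref{level}, and \eqref{level} follows.
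\end{proof}

\section{Applications to sumsets}\label{secapp}

\subsection{The representation function}

Let $N=e^T$, and let $V_T=\sum_{\lambda<N}d_\lambda\lambda$, where the digits are independent and uniform. Thus $V_T\in S$. Put
\[
F(\theta)=\mathbb E\,e(\theta V_T),\qquad
\varrho(n)=N\,\PP(V_T=n),\qquad
\varrho_X(n)=N\int_{|\theta|\le X/N}F(\theta)e(-n\theta)\,d\theta.
\]
Note that $|F(\theta)|^2=\Phi(\theta;[0,T))$. The next result says that at regular scales the representation function $\varrho$ varies slowly, even along the primes. Let $\Lambda$ be the von Mangoldt function.

\begin{proposition}\label{smooth}
Fix a large $t_0$ and $\eps>0$. For every sufficiently large $X$, and every $t_0$-regular $T$ that is large in terms of $X$,
\begin{gather}
\frac1N\sum_{n\in\Z}|\varrho(n)-\varrho_X(n)|^2=N\int_{X/N<|\theta|\le1/2}|F|^2\le\eps,\label{tail}\\
\frac1N\sum_{1\le n<N}\Lambda(n)|\varrho(n)-\varrho_X(n)|^2\le3\eps.\label{primetail}
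\end{gather}
\end{proposition}

\begin{proof}
Let $t_0\le t\le T-\log2$. Apply Proposition \ref{mainbound} with $c=c_0/4$ at each of the values $t,t^{1/2},t^{1/4},\ldots$ that is at least $t_0$. The corresponding intervals $I'$ are consecutive, and no site lies in more than two of the intervals $I$. At the stage with value $t'$, cut the current interval of frequencies into cells of length $e^{\sqrt{t'}-T}$. The suprema of $\Psi(\cdot\,;I')e^{-cw(\cdot\,;I)}$ on these cells sum to at most $2\exp((\log t')^{1/2})$. Multiplying these bounds gives
\begin{equation}\label{integral}
N\int_{|\theta|\le e^t/N}\Psi(\theta;[T-t,T))\,e^{-c_0w(\theta;[T-t,T))/2}\,d\theta\lesssim_{t_0}\exp(5\ell^{1/2}).
\end{equation}

Suppose that $e^{t/2}<N|\theta|\le e^t$, and let $\tau$ be the depth of $\theta$. By regularity, each interval $[\tau+s,\tau+s\ell^2)$ with $1\le s\le t/(2\ell^2)$ contains an active site. Hence $w(\theta;[T-t,T))\gtrsim\ell/\log\ell$. By \eqref{spare} and \eqref{integral}, these $\theta$ contribute $O_{t_0}(\exp(-\ell^{2/3}))$ to the integral in \eqref{tail}. Summing over $t=2^{-i}(T-\log2)\ge\log X$ proves \eqref{tail}, where the equality is Parseval's identity.

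For \eqref{primetail}, let $E=\{|\theta|\le1/2:w(\theta;[0,T))\le(\log T)^2\}$. By \eqref{digits}, we have $N\Leb(E)\le\exp(O((\log T)^3))$. Write $\varrho-\varrho_X=h_1+h_2$, where $h_1$ collects the frequencies in $E$. By \eqref{spare} and \eqref{integral} with $t=T-\log2$, we have $N^{-1}\sum|h_2|^2=o(1/T)$. Since $\Lambda(n)\le T$, the contribution of $h_2$ is $o(1)$.

Put $Q=\exp(T^{1/4})$. We claim that
\begin{equation}\label{expsum}
\sum_{1\le n<N}(\Lambda(n)-1)e(n\theta)=O(NQ^{-1/3})\qquad(\theta\in E-E).
\end{equation}
Choose a reduced fraction $a/d$ with $d\le N/Q$ and $|\theta-a/d|\le Q/(dN)$. There are three cases.
\begin{itemize}
\item If $d=1$, use partial summation and the prime number theorem with error $O(Ne^{-c\sqrt T})$.
\item If $d>Q$, use Vinogradov's bound $O((Nd^{-1/2}+N^{4/5}+(Nd)^{1/2})T^4)$ for the sum with $\Lambda$ \cite[Chapter 25]{Davenport}, and the bound $O(d)$ for the geometric sum.
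\item If $1<d\le Q$, then for one of $p$ and $q$, say $p$, no power is divisible by $d$. So $\|p^j\theta\|\ge1/(2Q)$ whenever $p^j\le N/(2Q)$. In this range there is an active site among any $C\log Q$ consecutive powers of $p$. Thus $w(\theta;[0,T))\gtrsim T^{3/4}$, which is impossible for $\theta\in E-E$.
\end{itemize}
This proves \eqref{expsum}. Expanding $|h_1|^2$ and using $|F|\le1$, we get
\[
\frac1N\sum_{1\le n<N}(\Lambda(n)-1)|h_1(n)|^2=O\big((N\Leb E)^2Q^{-1/3}\big)=o(1).
\]
Since $N^{-1}\sum|h_1|^2\le\eps$ by \eqref{tail}, the bound \eqref{primetail} follows.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{primes}}

Let $\widehat\mu_\omega(x)=\mathbb E\,e(xY_\omega)$ and $f_{\omega,X}(y)=\int_{|x|\le X}\widehat\mu_\omega(x)e(-xy)\,dx$. We can couple the digits so that $V_T=NY_{\omega(T)}+O(1)$. So for fixed $X$, uniformly in $|x|\le X$ and in $n$,
\begin{equation}\label{compare}
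F(x/N)=\widehat\mu_{\omega(T)}(x)+o(1),\qquad\varrho_X(n)=f_{\omega(T),X}(n/N)+o(1).
\end{equation}
By Weyl's theorem, the mean over $T$ of a bounded function of $\omega(T)$ is its integral over $\Omega$, provided that the function is continuous off the null set $\bigcup_i\{\omega_i=0\}$.

The second assertion of the next lemma uses a standard density argument for self-similar measures; compare \cite{MS,PSS}.

\begin{lemma}\label{support}
For almost every $\omega\in\Omega$, the measure $\mu_\omega$ has a density $f_\omega\in L^2$, and $f_\omega>0$ almost everywhere on $K(\omega)$.
\end{lemma}

\begin{proof}
Let $\eps>0$. By Lemma \ref{regular}, \eqref{tail} and \eqref{compare}, there is $X$ such that for all $X'>X$,
\[
\int_\Omega\min\Big(1,\int_{X<|x|\le X'}|\widehat\mu_\omega|^2\Big)d\omega\le2\eps.
\]
Letting $X'\to\infty$ and then $\eps\to0$ proves the first assertion.

Let $G(\omega)=\{f_\omega>0\}$. By Poincar\'e recurrence, $\limsup_n\Leb G(\omega+n)>0$ for almost every $\omega$. Given $y\in K(\omega)$, fix the digits of an expansion of $y$ with $e^{\omega_i}g_i^{-j}\ge e^{-n}$. This shows that, up to a null set, $G(\omega)$ contains a translate of $e^{-n}G(\omega+n)$ lying within $O(e^{-n})$ of $y$. So no point of $K(\omega)$ is a Lebesgue density point of $K(\omega)\setminus G(\omega)$, and this set is null.
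\end{proof}

Since $0\in K(\omega)\subset[0,\infty)$, we have $\mu_\omega([0,1])>0$. The lemma therefore gives $\Theta>0$.

Let $a$ be either the constant function $1$ or $\Lambda$, and put
\[
D_a(T)=\frac1N\sum_{n\in S,\ 1\le n<N}a(n).
\]
By partial summation, $\sum_{n\in S,\,1\le n\le x}a(n)/n=\int_0^{\log x}D_a(T)\,dT+O(1)$. Higher prime powers contribute $O(1)$ when $a=\Lambda$. So both theorems follow if $D_a$ has mean $\Theta$.

For the upper bound, let $K_\eps(\omega)$ be the $\eps$-neighbourhood of $K(\omega)$, which is a union of $O(1/\eps)$ intervals. By \eqref{inclusion} and the prime number theorem,
\[
D_a(T)\le\Leb\big(K_\eps(\omega(T))\cap[0,1]\big)+o(1).
\]
Averaging over $T$ and letting $\eps\to0$ shows that the upper mean of $D_a$ is at most $\Theta$.

For the lower bound, let $\gamma>0$ and $\chi(v)=\min(1,|v|/\gamma)$. Since $\varrho$ vanishes off $S$, we have
\[
\mathbf 1_S(n)\ge\chi(\varrho(n))\ge\chi(\varrho_X(n))-\gamma^{-1}|\varrho(n)-\varrho_X(n)|.
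\]
Given $\eps>0$, use Lemma \ref{regular} to choose $t_0$ so that the $t_0$-regular numbers have lower density at least $1-\eps$. For these $T$ and large $X$, Proposition \ref{smooth}, the Cauchy--Schwarz inequality, \eqref{compare} and the prime number theorem give
\[
D_a(T)\ge\int_0^1\chi(f_{\omega(T),X}(y))\,dy-O(\sqrt\eps/\gamma)-o(1).
\]
Average over $T$. Then let $X\to\infty$, using that $f_{\omega,X}\to f_\omega$ in $L^2$ for almost every $\omega$, and let $\eps\to0$. The lower mean of $D_a$ is thus at least $\int_\Omega\int_0^1\chi(f_\omega(y))\,dy\,d\omega$. By Lemma \ref{support}, this tends to $\Theta$ as $\gamma\to0$. \qed

\end{document}
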